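\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\utype}{utype}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Alb}{Alb}
\def\C{\mathbb C}
\def\F{\mathcal F}
\def\cO{\mathcal O}
\def\pp{\mathfrak p}
\def\Car{\mathsf C}
\numberwithin{equation}{section}

\begin{document}

\title[Holonomy of a compact leaf]{The holonomy of a compact leaf and the global structure of codimension one foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\F$ be a codimension one foliation on a projective manifold, and let $G$ be the holonomy group of a compact leaf. If $G$ is virtually abelian, we show that $\F$ is defined by a closed rational $1$-form on a generically finite cover. If $G$ is solvable, we show that $\F$ is transversely affine. If $G$ is not virtually abelian, we show that $\F$ is the pull-back of a foliation on a projective surface; this last result holds on compact K\"ahler manifolds. Nothing is assumed about the normal bundle or the Ueda type of the leaf. This answers three questions of Claudon, Loray, Pereira and Touzet.
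\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\F$ be a singular codimension one holomorphic foliation on a compact K\"ahler manifold $X$. A compact leaf is a compact connected invariant hypersurface $Y$ which avoids the singularities of $\F$. It carries a holonomy representation
\[
\rho:\pi_1(Y)\longrightarrow \mathrm{Diff}(\C,0),
\]
whose image we denote by $G$. The group $G$ only describes $\F$ close to $Y$. Our aim is to show that its algebraic structure nevertheless governs $\F$ on the whole of $X$.

\subsection{Previous results}
This problem was posed and studied by Claudon, Loray, Pereira and Touzet \cite{CLPT}. Their results depend on the order $r\in\mathbb N\cup\{\infty\}$ of the normal bundle $N$ of $Y$ and on the Ueda type $\utype(Y)$.
\begin{itemize}
\item Suppose $X$ is projective and $G$ is abelian. Then $\F$ is defined by a closed rational $1$-form on a cover, except possibly when $G$ is formally linearizable and $r=\utype(Y)=\infty$ \cite[Theorem 3]{CLPT}.
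\item Suppose $X$ is projective and $G$ is solvable. Then $\F$ is transversely affine if $Y$ is a fiber of a fibration. The same holds if $\utype(Y)<\infty$, except possibly for one family of virtually abelian groups \cite[Propositions 7.2 and 7.3]{CLPT}.
\item Suppose $G$ is not virtually abelian. Then $\F$ comes from a surface provided $r<\infty$ and $\utype(Y)\ge r$ \cite[Theorem 5]{CLPT}.
\end{itemize}
Further cases are treated there under global hypotheses on the normal bundle $N\F$ of the foliation, such as $c_1(N\F)^2=0$. The general case is left open in Questions 1.4, 7.1 and 1.5 respectively. To our knowledge these questions have not been settled since. Related later work extends the factorization of $\rho$ to quasi-projective leaves \cite{CLPT2}, and proves that $G$ is finite when $\F$ is $p$-closed for almost all primes \cite{Liu}. We answer all three questions affirmatively.

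\subsection{Abelian holonomy}

\begin{THM}\label{A}
Let $\F$ be a codimension one foliation on a projective manifold $X$, with a compact leaf whose holonomy group is virtually abelian. Then there are a projective manifold $X'$ and a generically finite morphism $X'\to X$ such that the pull-back of $\F$ is defined by a closed rational $1$-form.
\end{THM}

The proof also shows that small divisors cause no divergence in this setting.

\begin{cor}\label{lin}
On a projective manifold, a formally linearizable holonomy group of a compact leaf is analytically linearizable.
\end{cor}

\subsection{Solvable holonomy}
Recall that the foliation defined by a rational $1$-form $\omega_0$ is transversely affine if $d\omega_0=\eta\wedge\omega_0$ for some closed rational $1$-form $\eta$.

\begin{THM}\label{B}
A codimension one foliation on a projective manifold which has a compact leaf with solvable holonomy group is transversely affine.
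\end{THM}

\subsection{Factorization}

\begin{THM}\label{C}
Let $\F$ be a codimension one foliation on a compact K\"ahler manifold $X$, with a compact leaf whose holonomy group is not virtually abelian. Then there are a projective surface $S$, a dominant meromorphic map $\pi:X\dashrightarrow S$ and a foliation $\mathcal G$ on $S$ such that $\F=\pi^*\mathcal G$.
\end{THM}

A conjecture formulated in \cite{CLLPT} predicts that a codimension one foliation on a projective manifold is either transversely projective or pulled back from a surface. Theorems \ref{B} and \ref{C} confirm it for all foliations with a compact leaf. We do not treat Theorems \ref{A} and \ref{B} on non-projective K\"ahler manifolds.

\subsection{Structure of the article}
Section \ref{S2} collects facts on the formal neighborhood of $Y$. A solvable holonomy group gives a formal transverse structure there, and the problem is to prove that it is algebraic. We do so by reduction modulo $p$, set up in Section \ref{S3}. The closed form attached to a foliation in characteristic $p$ comes from \cite{CLLPT}, and its polar divisor is studied in \cite{Men,MP}. When the canonical class of $\F$ is trivial, this divisor has bounded degree and lifts to characteristic zero \cite{LPT}. Here its degree may grow with $p$, and we control it through the denominators of the formal structure. Theorem \ref{A} is proved in Section \ref{S4} and Theorem \ref{B} in Section \ref{S5}. The latter also uses a classical dimension count, in the manner of \cite{Bost,BM}.

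Section \ref{S6} is independent of Sections \ref{S3}--\ref{S5} and proves Theorem \ref{C}. We extend a fibration of the leaf to its formal neighborhood, in the spirit of the stability theorems for fibrations of Horikawa \cite{Hor} and Siu--Beauville (see the appendix to \cite{Cat}).

\section{Neighborhoods of divisors}\label{S2}

Until Section \ref{S6}, $X$ is projective. We write $y$ for a local equation of $Y$, $Y(l)$ for the scheme $y^{l+1}=0$, and $Y(\infty)$ for the formal completion of $X$ along $Y$.

\subsection{Ueda type}
We refer to \cite[\S2]{CLPT} for the Ueda type and the Ueda class. We say that $Y$ is a \emph{fiber} if one of its multiples is a fiber of a fibration over a curve; in that case $r<\infty$ and $\utype(Y)=\infty$. A \emph{companion} of $Y$ is a nonzero effective divisor, disjoint from $Y$ and numerically proportional to $Y$. We use the following known facts.
\begin{enumerate}
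\item[(U1)] If $r<\infty$ and $\utype(Y)>r$, then $Y$ is a fiber (Neeman \cite[Theorem 5.1]{Nee}).
\item[(U2)] If $r=\utype(Y)=\infty$ and a positive power of $N$ extends to an element of $\Pic^\tau(X)$, then $Y$ has a companion (\cite[Theorem 5.6]{Nee}, \cite[Theorem 4.4]{CLPT}).
\item[(U3)] If $Y$ is not a fiber, then $H^1(X,\C)\to H^1(Y,\C)$ is injective, so that $\Pic^\tau(X)\to\Pic(Y)$ has finite kernel. Moreover, regular functions on $Y(\infty)$ are constant \cite[\S\S2.3--2.4]{CLPT}.
\item[(U4)] If $Y$ has two disjoint companions, then $Y$ is a fiber \cite[Theorem 2.1]{Tot}.
\item[(U5)] If $X$ is a surface and $\utype(Y)<\infty$, then a meromorphic section of a line bundle on $X$, defined near $Y$ and with poles only on $Y$, is rational (Ueda; see \cite[Theorem 2.6]{CLPT}).
\item[(U6)] If $\utype(Y)=k<\infty$, $j\neq0$ and $P\in\Pic^\tau(X)$, then $\cO(jY)\otimes P$ is not trivial on $Y(k)$.
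\end{enumerate}
For (U6), note that $H^1(Y,N^{-k})\to\Pic Y(k)$ is injective because $k\le r$. If the bundle is trivial on $Y$, it is the image of $j$ times the Ueda class.

\subsection{Formal transverse structures}\label{formal}
Let $G_1\subset G$ be the subgroup of elements tangent to the identity. A solvable non-abelian $G$ is formally conjugate, for some $k\ge1$, to a group acting by affine maps on $T=z^{-k}$. The conjugacy converges if $G_1$ is not cyclic. Such a group is virtually abelian if and only if its linear part is finite. A group which preserves a nonzero formal meromorphic $1$-form is abelian. For all this see \cite[\S5]{CLPT}.

Objects on a transversal which are invariant under $G$ propagate to $Y(\infty)$. We need two of them. Below, $\omega$ is a local generator of $N\F^*$.

\smallskip\noindent\emph{Closed forms.} If $G$ is formally linearizable, it preserves $dz/z$, and we set $k=0$, $n=1$. If $G$ is virtually abelian but not abelian, it preserves $(dz/z^{k+1})^{\otimes n}$ for some $n$. In both cases put
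\[
L=N\F\otimes\cO(-(k+1)Y).
\]
We obtain a nowhere vanishing section $\hat\sigma$ of $L^n$ on $Y(\infty)$ such that $(\omega/y^{k+1})^{\otimes n}/\hat\sigma$ is locally a power of a closed form. Equivalently, $\hat\sigma$ is horizontal along $\F$ for Bott's partial connection.

\smallskip\noindent\emph{Affine structures.} A formal affine structure is a meromorphic connection on $N\F|_{Y(\infty)}$, with poles only on $Y$, given locally by a closed form $\eta$ with $d\omega=\eta\wedge\omega$. If $G$ is solvable and non-abelian, the coordinate $T$ gives such a structure $\hat\eta$. It has a logarithmic pole with residue $k+1$. It is the \emph{only} formal affine structure, since two of them differ by a closed form tangent to $\F$, hence invariant under $G$.

\smallskip
Fix rational forms $\omega_0,\eta_0$ such that $\omega_0$ defines $\F$ and $d\omega_0=\eta_0\wedge\omega_0$. The two structures can be written $f\omega_0^{\otimes n}$ and $\eta_0+f\omega_0$, for a formal meromorphic function $f$. We call them \emph{algebraic} if $f$ is algebraic over $\C(X)$. If $\hat\sigma$ is algebraic, the closed form $f^{1/n}\omega_0$ gives the conclusion of Theorem \ref{A}. If $\F$ has an affine structure on a generically finite cover, for instance if $\hat\eta$ is algebraic, then the average of its Galois conjugates shows that $\F$ is transversely affine.

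\subsection{Algebraicity}

\begin{lemma}\label{section}
Let $\dim X\ge3$ and let $f$ be a formal meromorphic function along $Y$. For a very general hyperplane section $X'$, the leaf $Y'=Y\cap X'$ has the same holonomy group, order $r$ and Ueda type as $Y$. If $f|_{X'}$ is algebraic over $\C(X')$, then $f$ is algebraic over $\C(X)$.
\end{lemma}
\begin{proof}
The Lefschetz theorem preserves $G$ and $r$. Kodaira vanishing makes $H^1(Y,N^{-j})\to H^1(Y',N^{-j})$ injective, which preserves the Ueda type. Choose a countable field $k_0$ of definition for $X$, $Y$, $f$ and a general pencil. Let $X'$ be a member of the pencil whose parameter $t$ is transcendental over $k_0$. Then $k_0(t)(X')=k_0(X)$, and the local rings at the generic points of $Y'$ and $Y$ coincide, as do their completions. Finally, an algebraic relation over $\C(X')$ descends to $k_0(t)(X')$ by linear algebra.
\end{proof}

\begin{lemma}\label{maximal}
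Let $X$ be a surface and $r=\infty$. We can replace $X$ by a generically finite cover, without changing $Y(\infty)$, so that every algebraic formal meromorphic function is rational.
\end{lemma}
\begin{proof}
Let $f$ be algebraic and not rational, and let $\Sigma$ be the normalization of $X$ in $\C(X)(f)$. Since $Y(\infty)$ is normal, $\Sigma\to X$ has a section over $Y(\infty)$. The complete local rings of $\Sigma$ are domains of dimension two, so $\Sigma\to X$ is \'etale along the image $Y'$ of $Y$. On a resolution of $\Sigma$, the pull-back of $Y$ is $Y'+Y''$, where $Y''\ne0$ is disjoint from $Y'$ and has square zero. By the Hodge index theorem, $Y''$ is a companion of $Y'$. Repeating the construction would produce two disjoint companions, which (U4) forbids.
\end{proof}

In the next lemma $X$ is a surface over any algebraically closed field, $Y^2=0$, and $A$ is very ample. Let $V_d$ be the space of polynomials $Q=\sum_{i=0}^dq_it^i$ with $q_i\in H^0(X,A^{d-i})$. For $f\in H^0(Y(\infty),A)$ we have $Q(f)\in H^0(Y(\infty),A^d)$.

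\begin{lemma}\label{count}
Given $c$, the following holds for every $d$ large enough in terms of $c$ and $A\cdot Y$. If every nonzero $Q(f)$ with $Q\in V_d$ vanishes along $Y$ to order at most $cd$, then $Q(f)=0$ for some nonzero $Q\in V_d$.
\end{lemma}
\begin{proof}
We have $\dim V_d\ge d^3/6$. Filter the space of all $Q(f)$ by the order along $Y$. There are at most $cd+1$ graded pieces, and each consists of sections of a line bundle of degree $dA\cdot Y$ on $Y$. So this space has dimension at most $(cd+1)(dA\cdot Y+1)$.
\end{proof}

\section{Reduction modulo $p$}\label{S3}

In this section $X$ is a surface with a very ample divisor $H$, and $K_\F$ is the dual of the tangent line bundle of $\F$.

\subsection{Limits}
Choose a finitely generated ring $R\subset\C$, smooth over $\mathbb Z$, over which all the data have good models. For a closed point $\pp$ of $\Spec R$, of characteristic $p$, let $X_\pp,Y_\pp,\F_\pp$ be the geometric fibers over $\overline{\mathbb F}_p$. We need the following cases of the Grothendieck--Katz conjecture.

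\begin{thm}[Chudnovsky--Chudnovsky, Andr\'e, Bost]\label{CAB}
Consider a flat connection on a smooth projective variety, defined over $R$, which has rank one or is an extension of the trivial connection by itself. If its monodromy is infinite, then the set of $\pp$ at which its $p$-curvature is nonzero is Zariski dense.
\end{thm}

See \cite{CC}, \cite[Corollaries 4.3.4, 4.3.6 and 7.1.3]{And} and \cite[Theorem 2.9]{Bost}.

Given a Zariski dense set $\mathcal P$ of closed points, fix an ultrafilter on $\mathcal P$ containing the trace of every nonempty open set. ``Almost all $\pp$'' refers to this ultrafilter. The word ``bounded'' and the symbol $O(\cdot)$ refer to constants independent of $\pp$. We identify the ultraproduct of the fields $\overline{\mathbb F}_p$ with $\C$, as an $R$-algebra.

Then every algebraic object on $X$ has reductions for almost all $\pp$. Conversely, divisors of bounded degree on the $X_\pp$ have a \emph{limit} on $X$, and so do rational functions with bounded poles. Sections of a fixed bundle on $Y_\pp(\infty)$ have a limit too, taken on each $Y(l)$ separately. Identities, non-vanishing and intersection numbers pass to the limit.

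\subsection{The $p$-divisor}
Near a regular point of $\F$, take \'etale coordinates $(x,y)$ in which $\F$ is given by
\[
v=\partial_x+a\,\partial_y,\qquad \omega=dy-a\,dx .
\]
Near $Y$ we take $Y=\{y=0\}$, so that $y$ divides $a$. The solutions of $d\omega=\eta\wedge\omega$ are the forms $\eta=a_y\,dx+u\omega$. In any characteristic,
\begin{equation}\label{closed}
d\eta=0\iff v(u)+a_yu=a_{yy},\qquad\quad d(w\omega)=0\iff v(w)+a_yw=0 .
\end{equation}

On $X_\pp$ we have $v^p=s\,\partial_y$, where $s=\omega(v^p)$ is a global section of $N\F\otimes K_\F^p$. Suppose that $s\neq0$ and that $s$ vanishes along $Y_\pp$ to order $m<p$. Write
\begin{equation}\label{Delta}
\operatorname{div}(s)=mY_\pp+E+pD ,
\end{equation}
where $D$ and $E$ are effective, do not contain $Y_\pp$, and the coefficients of $E$ are less than $p$. Then $E\cdot H=O(p)$ and $D\cdot H$ is bounded. Hence the line bundles $M_\pp=K_\F(-D)$ have a limit $M$.

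\begin{lemma}\label{basic}
\begin{enumerate}
\item The form $\omega/s$ is closed, $ds/s$ is an affine structure, and the components of $E$ are invariant.
\item The local intersection numbers of $Y_\pp$ with any other irreducible invariant curve are multiples of $p$.
\item If a formal function $f$ along $Y_\pp$ satisfies $v(f)\equiv0 \bmod y^l$, then $f$ is a $p$-th power modulo $y^{l-m+1}$. Formal and rational first integrals are $p$-th powers.
\end{enumerate}
\end{lemma}
\begin{proof}
The identity $[v,v^p]=0$ reads $v(s)=a_ys$, which gives (1). If $z$ is an equation of an invariant curve, then $z|_{Y_\pp}$ divides its own derivative, which gives (2). For (3), we have $sf_y=v^p(f)\equiv0\bmod y^l$. So $f_y\equiv0\bmod y^{l-m}$, and then $f_x\equiv0\bmod y^{l-m+1}$.
\end{proof}

Let $\Car$ be the Cartier operator on closed $1$-forms. It satisfies
\[
\Car(f^p\alpha)=f\,\Car\alpha,\qquad \Car(df/f)=df/f,\qquad (\Car\alpha)(\xi)^p=\alpha(\xi^p)-\xi^{p-1}(\alpha(\xi)).
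\]
The $p$-curvature of $d+\alpha$ is $\xi\mapsto(\alpha-\Car\alpha)(\xi)^p$, and we call $\alpha-\Car\alpha$ its $p$-curvature form. Let $\vartheta_\pp\in H^0(Y_\pp,\Omega^1)$ be the $p$-curvature form of Bott's connection on $N^*$. Since $v(y)=a$, we have
\begin{equation}\label{lead}
s\equiv\vartheta_\pp(v)^p\,y \mod y^2 .
\end{equation}

\begin{lemma}\label{companion}
If $Y$ has a companion and $s\ne0$, then the invariant curves of $\F_\pp$ which are disjoint from $Y_\pp$ have bounded total degree.
\end{lemma}
\begin{proof}
Let $Y^*\equiv jY$ be a companion, with $j$ an integer. Numerically trivial line bundles are torsion over $\overline{\mathbb F}_p$. So $t(Y_\pp^*-jY_\pp)=\operatorname{div}f$ for some $t>0$, which we take minimal. For large $p$, minimality shows that $f$ is not a $p$-th power. By Lemma \ref{basic}(3), $\frac{df}f\wedge\omega$ is then a nonzero section of the fixed bundle $K_X\otimes N\F(Y+Y^*)$. An irreducible curve disjoint from $Y_\pp$ either lies in $Y^*_\pp$ or is disjoint from it. In the second case $f$ is constant on the curve. If the curve is also invariant, the section above vanishes on it.
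\end{proof}

\subsection{Denominators}\label{jumps}
Assume that $Y$ is not a fiber, and let $\hat\varphi$ be $\hat\sigma$ or $\hat\eta$. We normalize $\hat\sigma$ so that it generates $L^n|_Y$ over $R$. By uniqueness (using (U3) for $\hat\sigma$), $\hat\varphi$ is defined over the fraction field of $R$.

Lift $\pp$ to an embedding of $R$ into the Witt ring $\Lambda=W(\overline{\mathbb F}_p)$. This is possible because $R$ is smooth and countable, so that a generic lift is injective. Let $e_j\ge0$ be the least integer such that $p^{e_j}\hat\varphi$ has coefficients in $\Lambda$ modulo $y^{j+1}$ in every chart. For $\hat\eta$, this refers to the regular part of the function $u$. Put $e_{-1}=0$, and call $j$ a \emph{jump} if $e_j>e_{j-1}$.

Below the first jump, $\hat\varphi$ can be reduced modulo $p$. Let $j$ be a jump and $j'\le\infty$ the next one. Then $p^{e_j}\hat\varphi$ reduces, modulo $y^{j'}$, to a global solution of the associated \emph{homogeneous} equation, and this solution vanishes along $Y_\pp$ to order exactly $j$. For $\hat\sigma$ it is a horizontal section of $L^n$. For $\hat\eta$ it is a section $w\omega$ of $N\F^*$ with $v(w)+a_yw\equiv0$.

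\section{Abelian holonomy}\label{S4}

\subsection{Reduction to two cases}
Let $G$ be virtually abelian. If $G$ is abelian, \cite[Theorem 3]{CLPT} gives Theorem \ref{A} except in the following case.
\begin{enumerate}
\item[(I)] $G$ is formally linearizable and $r=\utype(Y)=\infty$. Here $k=0$.
\end{enumerate}

Suppose that $G$ is not abelian. Then its linear part is finite, of order $r$. If $Y$ is a fiber, a base change makes $N$ trivial. The holonomy group then lies in $G_1$, which is abelian, and \cite[Theorem 3]{CLPT} applies again. Otherwise $\utype(Y)\le r$ by (U1). If $G_1$ is not cyclic, then $\hat\sigma$ converges, and it is algebraic by (U5) and Lemma \ref{section}.

If $G_1$ is cyclic, then $G$ acts on a suitable $T=z^{-k}$ as the group of maps $T\mapsto\pm T+j$, $j\in\mathbb Z$. So $r$ divides $2k$ but not $k$. The translation parts form a nonzero class in the cohomology of a real rank one local system on $Y$. By Hodge theory its image in $H^1(Y,N^{-k})$ is nonzero. Up to a constant, this image is the Ueda class of order $k$. We are therefore in the following case.
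\begin{enumerate}
\item[(II)] $\utype(Y)=k$ and $r=2k$.
\end{enumerate}

It remains to prove that $\hat\sigma$ is algebraic in cases (I) and (II). By Lemma \ref{section} we may assume that $X$ is a surface.

\subsection{The $p$-divisor near the leaf}

\begin{lemma}
There is a Zariski dense set $\mathcal P$ on which $s$ vanishes along $Y_\pp$ to order exactly $m=k+1$.
\end{lemma}
\begin{proof}
In case (I), apply Theorem \ref{CAB} and \eqref{lead}.

In case (II), pass to the \'etale cover $Y'(\infty)$ of $Y(\infty)$ which kills the linear holonomy. There $dT$ is single-valued. On each chart, represent the polar part of $T$ by an algebraic function $t_i$ with a pole of order $k$. The functions $t_i-t_j$ and $v(t_i)$ are regular. The restriction of $(t_i-t_j,\ v(t_i)dx)$ to $Y'$ is a de Rham cocycle with the periods of $dT$, up to sign. It thus defines an extension of the trivial connection by itself with infinite monodromy. The $p$-curvature of this extension on $\partial_x$ is
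\[
\partial_x^{p-1}\bigl(v(t_i)|_{Y'}\bigr)=v^p(t_i)|_{Y'}=(s\,\partial_yt_i)|_{Y'} .
\]
Since $\partial_yt_i$ has a pole of order $k+1$, Theorem \ref{CAB} concludes.
\end{proof}

We work with this set $\mathcal P$.

\begin{lemma}\label{intsigma}
Fix an integer $\nu$. For almost all $\pp$, the section $\hat\sigma$ has no jump below $p\nu$.
\end{lemma}
\begin{proof}
Let $r_\pp$ be the order of $N$ on $Y_\pp$. It equals $2k$ in case (II), and it exceeds any given bound in case (I), for almost all $\pp$. In particular $r_\pp>k$.

Let $j$ be a jump; it is positive by our normalization. The leading coefficient of the associated solution is a nonzero section of $N^{-j}$. So $r_\pp$ divides $j$, and this coefficient vanishes nowhere. As all jumps are multiples of $r_\pp$, we may divide the solution by the reduction of $\hat\sigma$ to get a first integral $f$ modulo $y^{j+r_\pp}$, of order $j$. By Lemma \ref{basic}(3), $f$ is a $p$-th power modulo $y^{j+1}$. Hence $j=pi$, and the $p$-th root of the leading coefficient trivializes $N^{-i}$. So every jump is a multiple of $pr_\pp$. This settles case (I).

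In case (II), it follows that $f$ is defined modulo $y^{p(i+r)}$. It is a $p$-th power modulo $y^{p(i+r)-k}$. Its $p$-th root is a global function modulo $y^{i+r}$, of order $i$, which trivializes $\cO(-iY)$ on $Y_\pp(r-1)$. If we had $i<\nu$ for almost all $\pp$, the limit would contradict (U6), because $r-1\ge k$.
\end{proof}

\begin{lemma}\label{disjoint}
For almost all $\pp$, the divisor $E$ of \eqref{Delta} is disjoint from $Y_\pp$. Moreover, $M^n$ is trivial on $Y(l)$ for every $l$.
\end{lemma}
\begin{proof}
Fix $\nu$ and let $\sigma$ be the reduction of $\hat\sigma$ modulo $y^{p\nu}$. The section $s_1=s/y^m$ of $L\otimes K_\F^p$ is horizontal, so $s_1^n/\sigma$ is a first integral modulo $y^{p\nu}$. By Lemma \ref{basic}(3), its derivative in $y$ vanishes modulo $y^{p\nu-m}$. Since $s_1$ is prime to $y$, we get $\partial_ys_1\in(s_1,y^{p\nu-m})$.

Suppose that a component $Z=\{z=0\}$ of $E$ passes through a point $q\in Y_\pp$. Write $s_1=z^\mu t$, where $p\nmid\mu$ and $t$ does not vanish identically on $Z$. In the complete local ring at $q$ we obtain
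\[
t\,\partial_yz\in(z,\,y^{p\nu-m}).
\]
By Lemma \ref{basic}(2), $t\,\partial_yz$ has at least $p(p\nu-m)$ zeros above $q$ on the normalization of $Z$.

On the other hand, $Z$ and the divisor of $t$ have degree $O(p)$, so $t$ has $O(p^2)$ zeros on $Z$. The differential $dz|_Z$ is a nonzero section of $\Omega^1_X(Z)|_Z$, so it has at most $Z^2+O(Z\cdot H)=O(p^2)$ zeros. Near $q$ it equals $(\partial_yz)\,\omega$, because $Z$ is invariant. These bounds do not depend on $\nu$, and we get a contradiction for large $\nu$.

Let $\tau$ be an equation of $D$. We now know that $s_1/\tau^p$ is a horizontal section of $L\otimes M_\pp^p$ with no zero on $Y_\pp$. Hence $(s_1/\tau^p)^n/\sigma$ is a $p$-th power modulo $y^{p\nu-k}$. Its $p$-th root trivializes $M_\pp^n$ on $Y_\pp(\nu-1)$. As $\nu$ is arbitrary, the last assertion follows.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
By \eqref{Delta} we have $L\otimes M_\pp^p\simeq\cO(E)$. Intersecting with ample classes on $X$ and letting $p$ grow, we see that $M$ is pseudoeffective. Also $M\cdot Y=0$ by Lemma \ref{disjoint}. By the Hodge index theorem, the Zariski decomposition of $M$ has the form
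\[
M\equiv cY+B,\qquad c\in\mathbb Q_{\ge0},
\]
where $B$ is supported on a negative definite configuration of curves $B_i$ disjoint from $Y$. We claim that the support of $E$ has bounded degree.

Suppose $c=0$. Choose $H'=H+\sum b_iB_i$ with $b_i\ge0$ and $H'\cdot B_i=0$ for all $i$. Let $E'$ be the part of $E$ with no component among the $B_i$. Then
\[
H\cdot E'\le H'\cdot E'=H'\cdot E=H'\cdot L,
\]
which proves the claim.

Suppose $c>0$. By Lemma \ref{disjoint}, some bundle $\cO(jY)\otimes P$ with $j>0$ and $P\in\Pic^\tau(X)$ is trivial on every $Y(l)$. By (U6) we are in case (I). By (U2), $Y$ has a companion, and Lemma \ref{companion} proves the claim.

Thus $E$ is supported on the reduction of a fixed curve in $X$ which is disjoint from $Y$. Now take a single suitable $\pp$, and intersect the relation $L\equiv E-p(cY+B)$ with the reductions of a basis of the N\'eron--Severi group of $X$. If $c>0$, we replace $cY$ by a multiple of the companion. We find that $L$ is numerically equivalent on $X$ to a $\mathbb Q$-divisor disjoint from $Y$.

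We finish as in \cite[Propositions 6.8 and 7.4]{CLPT}. Some power of $L^n$ has the form $\cO(D')\otimes P$, with $D'$ disjoint from $Y$ and $P\in\Pic^\tau(X)$. The bundle $P$ is trivial on $Y$, hence torsion by (U3). So a further power of $L^n$ has a rational section with no zeros or poles on $Y$. Its quotient by the corresponding power of $\hat\sigma$ is a regular function on $Y(\infty)$, hence constant. Therefore $\hat\sigma$ is algebraic. \qed

\begin{proof}[Proof of Corollary \ref{lin}]
If $r=\infty$, we are in case (I), by \cite[Proposition 6.1]{CLPT}. Then $\hat\sigma$ is algebraic, hence convergent, and $G$ preserves a convergent logarithmic $1$-form. If $r<\infty$, then $G$ is finite or contains a contraction, and the result is classical.
\end{proof}

\section{Solvable holonomy}\label{S5}

\subsection{The remaining case}\label{setup}
By Theorem \ref{A}, (U1) and \cite[Propositions 7.2 and 7.3]{CLPT}, it suffices to prove Theorem \ref{B} when $G$ is non-abelian and $r=\utype(Y)=\infty$. We show that $\hat\eta$ is then algebraic. By Lemmas \ref{section} and \ref{maximal}, we may assume that $X$ is a surface and that algebraic formal functions are rational.

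We choose $\mathcal P$ as follows. If $Y$ has a companion, we take the $\pp$ with $\vartheta_\pp\neq0$; they are dense by Theorem \ref{CAB}.

Suppose that $Y$ has no companion. Let $J$ be the identity component of the kernel of $\Jac(Y)\to\Alb(X)$. The flat bundle $N^*$ extends to $\Jac(Y)$. Its restriction to $J$ has infinite monodromy: otherwise a power of $N$ would come from $\Pic^0(X)$, contrary to (U2). We take the $\pp$ at which this restriction has nonzero $p$-curvature. For almost all of them,
\begin{equation}\label{notglobal}
\vartheta_\pp\text{ is not the restriction of a regular $1$-form on }X_\pp .
\end{equation}

In both situations $\vartheta_\pp\ne0$, so $m=1$ in \eqref{Delta}. We write $s=\tau^ps_0$, where $\tau$ is an equation of $D$.

\subsection{The affine structure modulo $p$}

\begin{lemma}\label{inteta}
For almost all $\pp$:
\begin{enumerate}
\item $E$ meets $Y_\pp$;
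\item $N\F^*$ has no nonzero closed section on $Y_\pp(\infty)$;
\item $\hat\eta$ has no jump.
\end{enumerate}
\end{lemma}
\begin{proof}
By uniqueness of $\hat\eta$, there is no formal affine structure on $Y(\infty)$ with a logarithmic pole of residue $1$. The solutions of this problem modulo $y^l$ form a finite-dimensional affine space, and an inverse limit of nonempty such spaces is nonempty. So for some $l$ there is no solution modulo $y^l$. The same then holds for almost all $\pp$.

If (1) failed, $ds_0/s_0$ would be a solution.

Let $w\omega$ be a global section of $N\F^*$ of order exactly $j$ along $Y_\pp$, with $v(w)+a_yw\equiv0\bmod y^{j+1}$. Then $ws$ has order $j+1$ and is a first integral modulo $y^{j+2}$. By Lemma \ref{basic}(3), $p$ divides $j+1$. The leading coefficient of $w$ is a section of a line bundle of degree zero, so it vanishes nowhere. If $w$ solves the equation modulo $y^{j+p}$, then $-dw/w$ is an affine structure modulo $y^{p-1}$, with residue $-j=1$. This is impossible for $p>l$, which proves (2).

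The same argument shows that all jumps are congruent to $-1$ modulo $p$. Two jumps thus differ by at least $p$. So any jump would give a solution modulo $y^{j+p}$, which we have just excluded.
\end{proof}

Let $\eta=a_ydx+u\omega$ be the reduction of $\hat\eta$ to $Y_\pp(\infty)$. Both $\eta-ds_0/s_0$ and $\omega/s_0$ are closed forms tangent to $\F_\pp$. Their quotient $us_0-\partial_ys_0$ is a regular first integral, hence a $p$-th power $\lambda^p$. Thus
\begin{equation}\label{eta}
\eta=\frac{ds_0}{s_0}+\lambda^p\frac{\omega}{s_0},\qquad \lambda\in H^0(Y_\pp(\infty),M_\pp).
\end{equation}
Put $h=\tau\lambda$, a formal section of $K_\F$, and
\begin{equation}\label{theta}
\theta=\Car\eta-\eta=\lambda\,\Car\Bigl(\frac\omega{s_0}\Bigr)-\lambda^p\frac{\omega}{s_0}.
\end{equation}

\begin{lemma}\label{thetaprop}
The form $\theta$ is a closed regular $1$-form on $Y_\pp(\infty)$, with $\theta(v)=h$ and $\theta|_{Y_\pp}=k\vartheta_\pp$. It is divisible by $\lambda$. The section $\lambda|_{Y_\pp}$ is nonzero and has a zero.
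\end{lemma}
\begin{proof}
The form $\theta$ is independent of the choice of $\omega$, because $\Car$ fixes logarithmic derivatives. It is regular because the residue $k+1$ lies in $\mathbb F_p$. From \eqref{theta} we get $\theta(v)=\lambda(s/s_0)^{1/p}=h$. On $Y_\pp$ we have $\lambda^p=ks_0/y$. Together with \eqref{lead} and Lemma \ref{inteta}(1), this gives the assertions about restrictions to $Y_\pp$.

Consider a component of $E$ of multiplicity $\mu<p$ which meets $Y_\pp$. It is invariant, so $\lambda^p=us_0-\partial_ys_0$ has order exactly $\mu-1$ along each of its formal branches. Hence $\mu=1$, and $\lambda$ has no factor in common with $s_0$. By \eqref{theta}, $\theta/\lambda$ is regular outside $\{s_0=0\}$. It is therefore regular in codimension one, and so everywhere.

For closedness, expand the regular part of $\hat\eta$ over $\Lambda$ at a point of $Y$, as
\[
\sum x^iy^j\Bigl(\alpha_{ij}\frac{dx}x+\beta_{ij}\frac{dy}y\Bigr).
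\]
Since $\hat\eta$ is closed, $j\alpha_{ij}=i\beta_{ij}$. Writing this for $(pi,pj)$ and dividing by $p$ gives $j\alpha_{pi,pj}=i\beta_{pi,pj}$. Modulo $p$, this says that $\Car\eta$ is closed.
\end{proof}

We denote by $h_\infty,\lambda_\infty,\theta_\infty$ the limits of $h,\lambda,\theta$ on $Y(\infty)$. By Lemma \ref{thetaprop}, $\theta_\infty$ is closed, $\theta_\infty(v)=h_\infty\ne0$, and $\theta_\infty$ is divisible by $\lambda_\infty$. Moreover $\lambda_\infty|_Y$ is nonzero and has a zero.

\subsection{Algebraicity of the $p$-curvature}
Choose a very ample $A$ and a section $b$ of $A\otimes K_\F^{-1}$ which lies in the ideal of the singular scheme of $\F$ and does not vanish identically on $Y$. Put $f=bh\in H^0(Y_\pp(\infty),A)$.

\begin{lemma}\label{halg}
There is a constant $c$ with the following property. For each $d\ge1$ and almost all $\pp$, every nonzero $Q(f)$ with $Q\in V_d$ vanishes along $Y_\pp$ to order at most $cd$. Consequently $h_\infty$ is rational.
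\end{lemma}
\begin{proof}
Let $Z$ be a component of $E$ through a point $q\in Y_\pp$, and let $\tilde Z$ be its normalization. By \eqref{eta}, on the formal branches of $Z$ at points of $Y_\pp$ we have
\[
h^p\,\omega=-ds .
\]
The rational section $-ds/\omega$ of $K_\F^p$ on $\tilde Z$ is thus formally a $p$-th power, so it is a $p$-th power. Hence $h$ restricts to a rational section of $K_\F$ on $\tilde Z$. By the choice of $b$, the product $bh^p$ is regular on $\tilde Z$, and so $bh$ is regular. It follows that $Q(f)$ restricts to a global regular section of $A^d$ on $\tilde Z$.

Write $Q(f)=y^j\varphi$ with $\varphi|_{Y_\pp}\neq0$. Then $\varphi|_{Y_\pp}$ has $dA\cdot Y<p$ zeros, whereas $(Z\cdot Y_\pp)_q\ge p$. So $\varphi$ does not vanish on the germ of $Z$ at $q$, and $Q(f)|_{\tilde Z}\ne0$. This section has at least $jp$ zeros. Therefore
\[
jp\le d\,A\cdot Z=O(dp),
\]
which is the required bound.

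By Lemma \ref{count}, $f$ satisfies a nonzero equation $Q\in V_d$, with $d$ independent of $\pp$. In the limit, $h_\infty$ is algebraic, hence rational.
\end{proof}

\begin{lemma}\label{thetaglobal}
The form $\theta_\infty$ is the restriction of a holomorphic $1$-form on $X$.
\end{lemma}
\begin{proof}
Let $q\in Y$ be a zero of $\lambda_\infty$, and let $\hat\Gamma\neq Y$ be a formal branch of $\{\lambda_\infty=0\}$ at $q$. The form $\theta_\infty$ vanishes along $\hat\Gamma$. So does the nonzero rational section $h_\infty$. Hence $\hat\Gamma$ is a branch of an algebraic curve $\Gamma$. It is not invariant, because $\F$ is regular at $q$.

In a chart at $q$, write $\theta_\infty=h_\infty dx+g\omega$. The formal function $g$ vanishes on $\hat\Gamma$, and closedness reads
\begin{equation}\label{ode}
v(g)=\partial_yh_\infty-a_yg .
\end{equation}
Choose a very ample $A'$ and $b'\in H^0(X,A')$ with $b'(q)\neq0$, such that the chart and $h_\infty$ are regular outside $\operatorname{div}b'$ and $b'g\in H^0(Y(\infty),A')$. We apply Lemma \ref{count} to $b'g$.

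Let $\varphi=Q(b'g)/b'^d$ be nonzero, where $Q\in V_d$. Let $j$ and $i$ be its orders along $Y$ and $\hat\Gamma$. Restricting $Q(b'g)/y^j$ to $Y$ gives $i\le dA'\cdot Y$. Since $\hat\Gamma$ is not invariant, $v^i(\varphi)$ does not vanish on $\hat\Gamma$. Since $Y$ is invariant, $v^i(\varphi)$ is divisible by $y^j$.

By \eqref{ode}, $v^i(\varphi)$ is a polynomial in $g$ whose coefficients are rational functions with poles bounded by $(d+c_0i)\operatorname{div}b'$, for a constant $c_0$. On $\hat\Gamma$ it equals its constant coefficient. Counting the zeros of this coefficient on $\Gamma$, we get
\[
j\le(d+c_0i)\,A'\cdot\Gamma\le c_1d ,
\]
with $c_1$ independent of $d$. So $g$ is algebraic, and $\theta_\infty$ is a closed rational form. Its polar curve $\Pi$ is disjoint from $Y$.

The classes of the components of $\Pi$ are linearly independent. Indeed, a relation would read $D_1\equiv D_2$, with $D_1,D_2$ effective and without common component. By the Hodge index theorem these would be two disjoint companions, contrary to (U4). Hence $H^1(X,\C)\to H^1(X\setminus\Pi,\C)$ is an isomorphism, and $\theta_\infty$ defines a class on $X$.

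The restriction of this class to $Y$ has type $(1,0)$. By (U3), it is therefore the class of a holomorphic form $\theta'$ on $X$. Then $\theta_\infty-\theta'$ is the differential of a rational function which is regular along $Y$. By (U3) again, this function is constant.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
Let $\theta'$ be the reduction of the global form $\theta_\infty$, and put $h'=\theta'(v)\in H^0(X_\pp,K_\F)$. For almost all $\pp$, the section $b(h-h')$ vanishes along $Y_\pp$ to any prescribed order. It has the form $Q(f)$ with $Q\in V_1$, so Lemma \ref{halg} gives $h=h'$. Then $\theta-\theta'$ is a closed section of $N\F^*$, and Lemma \ref{inteta}(2) gives $\theta=\theta'$.

Thus $k\vartheta_\pp$ is the restriction of a regular form on $X_\pp$. In view of \eqref{notglobal}, $Y$ must have a companion.

Furthermore, $\eta=ds/s+h^p\omega/s$ is now rational on $X_\pp$, and $\Car\eta-\eta$ is regular everywhere. Let $\{z=0\}$ be a polar curve of $\eta$. At its general point, take $j\ge0$ minimal such that $\eta\in z^{-j}\Omega^1(\log z)$. Then $\Car\eta\in z^{-\lceil j/p\rceil}\Omega^1(\log z)$, which forces $j\le1$. So $u$ has a pole of order one or two, and \eqref{closed} shows that the curve is invariant. Unless it is $Y_\pp$, the curve is disjoint from $Y_\pp$, because $\eta$ has no other pole on $Y_\pp(\infty)$.

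By Lemma \ref{companion}, the polar divisor of $\eta$ has bounded degree. The limit of the structures $\eta$ is therefore rational. This limit is $\hat\eta$. \qed

\section{Factorization}\label{S6}

Now $X$ is compact K\"ahler of dimension $n$, and $G$ is not virtually abelian. If $n=2$, then $Y$ has genus at least two and $(K_X+jY)^2>0$ for large $j$, so $X$ is projective and we take $S=X$. We assume $n\ge3$.

\subsection{A fibration on a cover of the leaf}
By \cite[Theorem 4]{CLPT}, the center $Z(G)$ is finite, and there is a fibration $Y\to C_0$ over a curve such that $\rho$ maps the fundamental group of a general fiber into $Z(G)$.

The linear part of $G$ has a torsion-free subgroup of finite index, and its preimage in $G$ meets $Z(G)$ trivially. On the corresponding cover of $Y$, the holonomy factors through the orbifold fundamental group of a curve. This orbifold is hyperbolic, since $G$ is not virtually abelian. After a further cover we obtain a finite \'etale cover $Y'\to Y$ and a fibration
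\[
f:Y'\longrightarrow C,\qquad g(C)\ge2,
\]
with connected fibers, such that the holonomy of $Y'$ factors through $\pi_1(C)$. The cover extends to a cover $U'$ of a tubular neighborhood of $Y$. The normal bundle of $Y'$ is $f^*N_C$, for a flat line bundle $N_C$ on $C$.

\begin{lemma}\label{kollar}
For every ample line bundle $A$ on $C$, we have $H^0(C,R^1f_*\cO_{Y'}\otimes A^{-1})=0$.
\end{lemma}
\begin{proof}
The sheaves $R^jf_*K_{Y'}$ are torsion-free and satisfy $H^1(C,R^jf_*K_{Y'}\otimes A)=0$. This is due to Koll\'ar \cite{Kol}, and to Takegoshi \cite{Tak} in the K\"ahler case. Duality gives $R^{n-2}f_*K_{Y'}=K_C$. Hence
\[
h^1(Y',f^*A^{-1})=h^{n-2}(Y',K_{Y'}\otimes f^*A)=h^0(C,K_C\otimes A)=h^1(C,A^{-1}).
\]
The Leray spectral sequence for $f^*A^{-1}$ gives the result.
\end{proof}

\subsection{Extension of the fibration}
Cover $C$ by small discs $C_i$ with coordinates $\xi_i$ and connected intersections, and put $W_i=f^{-1}(C_i)$. The holonomy is trivial on $W_i$. So $\F$ has a submersive first integral $y_i$ near $W_i$ which vanishes on $Y'$. On overlaps, $y_i$ is a function of $y_j$.

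\begin{lemma}\label{extend}
Each $\xi_i\circ f$ extends to a formal function $x_i$ along $W_i$. On overlaps, $x_i$ is a formal function of $(x_j,y_j)$.
\end{lemma}
\begin{proof}
Suppose that the $x_i$ have been constructed modulo $y_i^l$. Since $f_*\cO_{Y'}=\cO_C$, every function modulo $y_j^l$ along $W_i\cap W_j$ is a polynomial in $y_j$ whose coefficients are holomorphic functions of $x_j$. In particular $x_i=g_{ij}(x_j,y_j)$.

The obstruction to extending $x_i$ modulo $y_i^{l+1}$ is a class
\[
\delta_i\in H^1(W_i,f^*N_C^{-l})=H^0(C_i,R^1f_*\cO_{Y'}\otimes N_C^{-l}).
\]
It is represented by the differences of local extensions. The function $y_j$ is defined to all orders, so $g_{ij}$ turns local extensions of $x_j$ into local extensions of $x_i$. The chain rule then gives $\delta_i=(d\xi_i/d\xi_j)\,\delta_j$. Thus the $\delta_i\,\partial/\partial\xi_i$ glue to a global section of
\[
R^1f_*\cO_{Y'}\otimes(K_C\otimes N_C^l)^{-1}.
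\]
The bundle $K_C\otimes N_C^l$ has degree $2g(C)-2>0$, so this section is zero by Lemma \ref{kollar}.
\end{proof}

\subsection{Proof of Theorem \ref{C}}
\emph{Compact subvarieties in the leaves.} Let $F\subset W_i$ be a general fiber of $f$. Its normal bundle in $U'$ is trivial of rank two. The level sets of $(x_i,y_i)$ form a formal two-parameter deformation of $F$ with bijective Kodaira--Spencer map. Hence the Douady space of $U'$ is smooth of dimension two at $F$, and the deformations of $F$ fiber a neighborhood of $F$. The function $y_i$ is constant on these compact deformations. So there is a holomorphic function $x$ near $F$ such that $(x,y_i)$ is a proper submersion onto a bidisc, with central fiber $F$.

A tubular neighborhood of $F$ is a finite cover of a neighborhood in $X$ of a smooth fiber $F_0$ of $Y\to C_0$. The norms of $x$ and $y_i$ under this cover define a map to $\C^2$ with zero set $F_0$. This map is proper near $F_0$, and its second component is a first integral of $\F$. Let $F_1$ be a connected component of a general fiber. It is a compact submanifold of $X$ of codimension two, with trivial normal bundle. It is disjoint from $Y$, and all its small deformations are tangent to $\F$.

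\smallskip\noindent\emph{The map $\pi$.} Let $S_0$ be the component of the Douady space of $X$ through $F_1$. It is a surface, and it is compact by \cite{Fuj}. Its general member is tangent to $\F$, and the evaluation map from the universal family to $X$ is generically finite.

Suppose that two members pass through a general point of $X$. Deform the second one so that it keeps meeting the first. We obtain a compact one-parameter family whose members sweep out a compact invariant hypersurface through the given point. So $\F$ has infinitely many compact invariant hypersurfaces. By the Jouanolou--Ghys theorem \cite{Ghy}, it has a meromorphic first integral. Then $G$ is finite, a contradiction.

The evaluation map is therefore bimeromorphic. It gives a dominant meromorphic map $\pi:X\dashrightarrow S$ to a resolution $S$ of $S_0$. This map is holomorphic and proper near $F_1$. Its general fibers are connected and tangent to $\F$, so $\F=\pi^*\mathcal G$ for a foliation $\mathcal G$ on $S$. The surface $S$ is dominated by $X$, hence K\"ahler.

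\smallskip\noindent\emph{Projectivity of $S$.} Let $\mathcal K$ be the saturation of $\pi^*K_S$ in $\Omega^2_X$. By Lemma \ref{extend}, the formal forms $dx_i\wedge dy_i$ are proportional to one another. They are proportional to $\mathcal K$ along $F$, hence everywhere. So they define a nonzero morphism $f^*(K_C\otimes N_C^{-1})\to\mathcal K|_{Y'}$. For a K\"ahler class $\kappa$ on $X$, it follows that $\mathcal K\cdot Y\cdot\kappa^{n-2}>0$.

Resolve $\pi$ by a modification $\tilde X\to X$, and keep the same notation for pull-backs. By the Hodge index theorem, the form $q(\alpha,\beta)=\alpha\cdot\beta\cdot\kappa^{n-2}$ on $H^{1,1}(\tilde X,\mathbb R)$ has at most one positive eigenvalue. Since $q(Y,Y)=0$ and $q(Y,\mathcal K)>0$, some combination $\zeta$ of $Y$ and $\mathcal K$ has $q(\zeta,\zeta)>0$.

Assume that $S$ is not projective. Its N\'eron--Severi group is then negative semi-definite. So there is a nonzero $\alpha\in H^{1,1}(S,\mathbb R)$, with $\alpha^2\ge0$, orthogonal to all divisor classes. The class $\pi^*\alpha$ is $q$-orthogonal to $\pi^*K_S$, and to every divisor which does not dominate $S$. Neither $Y$ nor any exceptional divisor dominates $S$, since they avoid the fibers near $F_1$. Moreover, $\mathcal K$ differs from $\pi^*K_S$ by divisors which do not dominate $S$. Hence $q(\pi^*\alpha,\zeta)=0$.

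As $q(\pi^*\alpha,\pi^*\alpha)\ge0$, the class $\pi^*\alpha$ lies in the kernel of $q$. But for a K\"ahler class $\kappa_S$ on $S$,
\[
q(\pi^*\alpha,\pi^*\kappa_S)=(\alpha\cdot\kappa_S)\int_{F_1}\kappa^{n-2}\ne0 .
\]
This contradiction shows that $S$ is projective. \qed

\end{document}
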